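\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{conjecture}[proposition]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\Isom}{\mathsf{Isom}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{d}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\m}{\mathsf{m}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Gsf}{\mathsf{G}}
\newcommand{\Ksf}{\mathsf{K}}
\newcommand{\Msf}{\mathsf{M}}
\newcommand{\Asf}{\mathsf{A}}
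\newcommand{\Nsf}{\mathsf{N}}
\newcommand{\Psf}{\mathsf{P}}
\newcommand{\Qsf}{\mathsf{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title[Rigidity for PS-systems and the singularity conjecture]{Rigidity for Patterson--Sullivan systems beyond relative hyperbolicity and a counterexample to the singularity conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a version of the Kim--Zimmer rigidity theorem for Patterson--Sullivan systems in which the boundary map is defined on a Poisson boundary with no geometric structure and need not be injective. This removes the relative hyperbolicity assumption from their results on random walks on Gromov hyperbolic spaces and Teichm\"uller spaces. In higher rank we show that the assumption cannot be removed, and that the singularity conjecture is false: every irreducible lattice of real rank at least four, for instance $\mathsf{SL}(5,\mathbb Z)$, carries a finitely supported symmetric random walk whose stationary measure on the Furstenberg boundary is in the Lebesgue measure class.
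\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let a countable group $\Ga$ act by homeomorphisms on a compact metrizable space $M$, and let $\sigma:\Ga\times M\to\mathbb R$ satisfy $\sigma(\ga_1\ga_2,x)=\sigma(\ga_1,\ga_2x)+\sigma(\ga_2,x)$ up to a uniformly bounded error. A quasi-invariant probability measure $\mu$ on $M$ is a \emph{coarse Patterson--Sullivan measure} (PS-measure) of dimension $\delta$ if
\begin{equation}\label{eqn:PS}
\frac{d\ga^{-1}_*\mu}{d\mu}(x)\asymp e^{-\delta\sigma(\ga,x)}
\end{equation}
almost everywhere, uniformly in $\ga$. Kim and Zimmer call $(M,\Ga,\sigma,\mu)$ a \emph{PS-system} when it comes with magnitudes $\norm{\ga}_\sigma$ and shadows $\mathcal O_R(\ga)$ obeying axioms modelled on hyperbolic geometry \cite[Def.~1.24]{KZ}. Their main result extends a theorem of Tukia \cite{Tukia}.

\begin{theorem}\cite[Thm.~7.1]{KZ}\label{thm:KZ}
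Let $(M_i,\Ga_i,\sigma_i,\mu_i)$, $i=1,2$, be PS-systems of dimensions $\delta_i$, where the first is well-behaved and its conical limit set has full measure. Let $\rho:\Ga_1\to\Ga_2$ be an onto homomorphism and $f:M_1\to M_2$ an almost everywhere defined, measurable, $\rho$-equivariant injection. Unless $f_*\mu_1$ and $\mu_2$ are singular, $\delta_1\norm{\ga}_{\sigma_1}-\delta_2\norm{\rho(\ga)}_{\sigma_2}$ is bounded on $\Ga_1$.
\end{theorem}

To study a random walk with this theorem, one must first realize its Poisson boundary as a well-behaved PS-system. For this reason the random walk applications in \cite{KZ} all assume that the group is relatively hyperbolic.

In this paper we determine whether that assumption is needed. For Gromov hyperbolic spaces and Teichm\"uller spaces it is not. In higher rank it is, and there the conjecture motivating these applications turns out to be false. We describe these results first, and state the general rigidity theorem in Section~\ref{sec:thin intro}.

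Throughout, a probability measure $\m$ on $\Ga$ is \emph{admissible} if its support generates $\Ga$ as a semigroup. Its Green function and Green metric are
$$
G_\m(g,h)=\sum_{n\ge0}\m^{*n}(g^{-1}h)\quad\text{and}\quad \dist_G(g,h)=-\log\frac{G_\m(g,h)}{G_\m(\id,\id)}.
$$

\subsection{Random walks on Gromov hyperbolic spaces and Teichm\"uller spaces}\label{sec:settings}

We treat two settings at once.
\begin{enumerate}[label=(\alph*)]
\item $X$ is a proper geodesic Gromov hyperbolic space, $\Ga<\Isom(X)$ is non-elementary and discrete, and $\mu$ is a coarse Busemann PS-measure on the Gromov boundary $M$.
\item $X$ is the Teichm\"uller space of a closed orientable surface $\Sigma$ of genus at least two, $\Ga<\Mod(\Sigma)$ is non-elementary, and $\mu$ is a Busemann PS-measure on the Gardiner--Masur (horofunction) boundary $M$.
\end{enumerate}
In both, we fix $o\in X$ and use $\sigma(\ga,x)=\limsup_{p\to x}\dist_X(p,\ga^{-1}o)-\dist_X(p,o)$. An admissible $\m$ has a hitting measure $\nu$ on $M$ \cite{Kaimanovich,KM}; see \cite[Sect.~1.1]{KZ}.

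\begin{theorem}[see Section~\ref{sec:contracting} below]\label{thm:GH}
In either setting, let $\delta$ be the dimension of $\mu$ and let $\m$ be admissible with $\sum_\ga\m(\ga)e^{3\delta\dist_X(o,\ga o)}<+\infty$. The following are equivalent:
\begin{enumerate}
\item $\nu$ is not singular to $\mu$.
\item $C^{-1}\mu\le\nu\le C\mu$ for some $C\ge1$.
\item $\sup_{\ga\in\Ga}\abs{\dist_G(\id,\ga)-\delta\dist_X(o,\ga o)}<+\infty$.
\end{enumerate}
When they hold, $\Ga$ is finitely generated and $\ga\mapsto\ga o$ is a quasi-isometric embedding.
\end{theorem}

\begin{remark}
The earlier results assume at least a superexponential moment for a word metric, which implies our moment condition. In setting (a), Theorem~\ref{thm:GH} is due to Blach\`ere--Ha\"issinsky--Mathieu \cite{BHM} for symmetric walks on quasi-convex groups, to Gekhtman--Tiozzo \cite{GT} for geometrically finite groups, and to Kim--Zimmer \cite[Thm.~1.9]{KZ} for relatively hyperbolic groups. In setting (b), Kim--Zimmer proved $(1)\Rightarrow(3)$ for relatively hyperbolic groups, and the equivalence for parabolically geometrically finite groups.

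We do not claim that $3\delta$ is optimal, but an arbitrarily small exponent does not suffice. See Proposition~\ref{prop:m0} for $\Ga=\mathsf{PSL}(2,\mathbb Z)$, and compare Eskin--Rafi \cite{ER} for $\Mod(\Sigma)$.
\end{remark}

Kaimanovich and Masur suggested that in setting (b) a finitely supported $\m$ always gives a singular $\nu$ (\cite{KM}, \cite[Conj.~1.10]{KZ}). Theorem~\ref{thm:GH} confirms this for every subgroup whose orbit map is not a quasi-isometric embedding. In particular, we have the following.

\begin{corollary}\label{cor:twist}
Let $\Ga<\Mod(\Sigma)$ be a non-elementary subgroup containing a multitwist, for instance $\Ga=\Mod(\Sigma)$. If $\m$ is admissible and has all exponential moments in the Teichm\"uller metric, then $\nu$ is singular to each Busemann PS-measure of $\Ga$.
\end{corollary}

This was known for the Lebesgue measure class \cite{Gadre,GMT}, and for relatively hyperbolic $\Ga$ under a superexponential word moment \cite[Thm.~1.11]{KZ}.

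\subsection{Random walks on discrete subgroups of Lie groups}

Let $\Gsf$ be a connected semisimple Lie group with finite center and no compact factors, and let $\F=\Gsf/\Psf$ be its Furstenberg boundary. An admissible measure $\m$ on a Zariski dense subgroup has a unique stationary measure $\nu$ on $\F$. The following conjecture goes back to Kaimanovich--Le Prince \cite{KLP}; see \cite[Conj.~1.13]{KZ} and \cite{Benard}.

\begin{conjecture}[Singularity conjecture]\label{conj}
For a finitely supported admissible measure on a Zariski dense discrete subgroup of $\Gsf$, the measure $\nu$ is singular to Lebesgue measure.
\end{conjecture}

The conjecture was recently proved for $\mathsf{PSL}(2,\mathbb R)$ by B\'enard \cite{Benard} and Kosenko--Tiozzo \cite{KT}, and for many real hyperbolic lattices by Bogachev \cite{Bogachev}. When $\Gsf$ has property (T), it holds for subgroups of infinite covolume by Kim--Zimmer \cite{KZ2} and, for symmetric $\m$, by Lee--Tiozzo--Van Limbeek \cite{LTV}. Finitely supported measures with absolutely continuous $\nu$ were known on dense subgroups \cite{BPS,Bourgain,BQreg,Lequen}. We show that they also exist on lattices.

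\begin{theorem}[see Theorem~\ref{thm:stability} below]\label{thm:counter}
Suppose $\Gsf$ has real rank at least four and $\Ga<\Gsf$ is an irreducible lattice, uniform or not. Then $\Ga$ carries a finitely supported, symmetric, admissible probability measure whose stationary measure on $\F$ is equivalent to Lebesgue measure, with density in $L^2$.

Moreover, for every sufficiently large finite set $S\subset\Ga$, the measures with such a stationary measure have non-empty interior in the simplex of probability measures on $S$.
\end{theorem}

Thus Conjecture~\ref{conj} fails for $\mathsf{SL}(d,\mathbb Z)$ whenever $d\ge5$, and so does its generalization to PS-measures \cite[Conj.~1.14]{KZ}. Combining Theorem~\ref{thm:counter} with \cite{KZ2} gives a complete answer for simple groups in this range of ranks.

\begin{corollary}
If $\Gsf$ is simple of real rank at least four, then a Zariski dense discrete subgroup satisfies Conjecture~\ref{conj} if and only if it is not a lattice.
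\end{corollary}

\begin{remark}
Relative hyperbolicity cannot be dropped from \cite[Thm.~1.15]{KZ}. For the walks in Theorem~\ref{thm:counter}, that theorem would give $G_\m(\id,\ga)\asymp e^{-2\varrho(\kappa(\ga))}$, where $\kappa$ is the Cartan projection and $2\varrho$ is the sum of the positive roots with multiplicity. Sum over $\norm{\kappa(\ga)}\le n$ in a uniform lattice of rank $r$. The left side gives $O(n)$ by Equation~\eqref{eqn:kesten} below, while the right side is comparable to $n^r$.
\end{remark}

\begin{remark}
The following heuristic, which is not used in the proof, explains the number four. A walk conditioned on its limit point follows a flat and diffuses in $r-1$ transverse directions. Perturbing a walk with Lebesgue stationary measure places a weak potential along this flat. For directed polymers, a weak potential is harmless in transverse dimension at least three \cite{IS,Bolthausen}. The same threshold appears in the dichotomy for directional flows in \cite{BLLO}. We do not decide Conjecture~\ref{conj} for lattices of rank two or three.
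\end{remark}

\subsection{Thin Patterson--Sullivan systems}\label{sec:thin intro}

We now state the general result behind Theorem~\ref{thm:GH}. We write $\norm{\ga}$ for the magnitude.

\begin{definition}
A PS-system $(M,\Ga,\sigma,\mu)$ of dimension $\delta$ is \emph{thin} if there are $D>0$ and a finite set $F\subset\Ga$ such that:
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} $\norm{\id}=0$, $\norm{\ga^{-1}}=\norm{\ga}$, $\norm{\ga\ga'}\le\norm{\ga}+\norm{\ga'}$, and $\abs{\sigma(\ga,x)}\le\norm{\ga}$.
\item\label{T2} $\#\{\ga:\norm{\ga}\le n\}\le De^{\delta n}$ for all $n\ge0$.
\item\label{T3} For all $\ga\in\Ga$ and $x\in M$ there is $\alpha\in F$ such that $(\ga,\alpha x)$ is aligned.
\end{enumerate}
Here a pair $(\ga,x)$ is \emph{aligned} if every $y\in\Ga$ satisfies
$$
\sigma(y^{-1},x)\ge\norm{y}-D\quad\text{or}\quad\norm{\ga y}\ge\norm{\ga}+\norm{y}-D.
$$
\end{definition}

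\begin{theorem}[see Section~\ref{sec:rigidity} below]\label{thm:thin}
Suppose
\begin{itemize}
\item $(M,\Ga,\sigma,\mu)$ is a thin PS-system of dimension $\delta$ and $\Ga$ is non-amenable.
\item $\m$ is admissible and $\sum_\ga\m(\ga)e^{3\delta\norm{\ga}}<+\infty$.
\item $f$ is a measurable equivariant map from the Poisson boundary $(\partial_\m\Ga,\nu_0)$ to $M$.
\end{itemize}
If $\nu:=f_*\nu_0$ is not singular to $\mu$, then:
\begin{enumerate}
\item $\sup_{\ga\in\Ga}\abs{\dist_G(\id,\ga)-\delta\norm{\ga}}<+\infty$.
\item $\nu\ll\mu$, and $\log\frac{d\nu}{d\mu}$ is bounded on a set of full $\nu$-measure.
\item $\Ga$ is finitely generated and $\norm{\cdot}$ is quasi-isometric to a word length.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:thin} concerns random walks only, so it does not formally contain Theorem~\ref{thm:KZ}. For random walks, it trades injectivity and all geometric hypotheses on the source for thinness of the target.

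\section{Preliminaries}

\subsection{Notation}
The letters $C,c$ denote positive constants and $q$ a constant in $(0,1)$; all may change from line to line. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$. Actions are allowed to have finite kernel.

\subsection{Random walks}
Let $\m$ be admissible on a non-amenable group $\Ga$, and let $W_n$ be the associated right random walk. We use the following standard facts \cite{Woess,Kaimanovich}. First,
\begin{equation}\label{eqn:kesten}
\sup_{\ga}\m^{*n}(\ga)\le Cq^n.
\end{equation}
Second, $e^{-\dist_G(y,y')}$ is the probability that the walk started at $y$ visits $y'$. So $\dist_G$ satisfies the triangle inequality, and every non-negative $\m$-harmonic function $P$ on $\Ga$ satisfies
\begin{equation}\label{eqn:harnack}
P(y)\ge e^{-\dist_G(y,y')}P(y').
\end{equation}
Third, an equivariant image $(M,\nu)$ of the Poisson boundary is stationary, quasi-invariant, and ergodic. By martingale convergence, each Borel set $E\subset M$ satisfies
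\begin{equation}\label{eqn:SAT}
\Prob\left(\nu(W_n^{-1}E)\to1\right)=\nu(E).
\end{equation}

\part{Thin PS-systems}

\section{The rigidity theorem}\label{sec:rigidity}

In this section we prove Theorem~\ref{thm:thin}. Only Equation~\eqref{eqn:PS} and Properties \ref{T1}--\ref{T3} will be used. Since $\Ga$ is infinite, Property~\ref{T2} forces $\delta>0$.

The singular part of $\nu$ is carried by an invariant $\mu$-null set, so ergodicity gives $\nu\ll\mu$. Define
$$
h:=\frac{d\nu}{d\mu},\qquad P_y:=\frac{dy_*\nu}{d\mu},\qquad \varphi(\ga):=e^{\delta\norm{\ga}-\dist_G(\id,\ga)}.
$$
Fix an invariant set $M_0$ of full $\nu$-measure on which $0<h<+\infty$, the function $y\mapsto P_y(x)$ is $\m$-harmonic, and
\begin{equation}\label{eqn:P}
P_{\ga^{-1}}(x)\asymp h(\ga x)e^{-\delta\sigma(\ga,x)}.
\end{equation}
By Equations \eqref{eqn:harnack} and \eqref{eqn:P},
\begin{equation}\label{eqn:F}
h(\alpha x)\asymp h(x)\quad\text{for }\alpha\in F,\ x\in M_0.
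\end{equation}
If $(\ga,x)$ is aligned, then either alternative for $y=\ga^{-1}$, together with \ref{T1}, gives $\norm{\ga}-D\le\sigma(\ga,x)\le\norm{\ga}$. Hence for aligned pairs with $x\in M_0$,
\begin{equation}\label{eqn:lower}
\varphi(\ga)h(x)\le e^{\delta\norm{\ga}}P_{\ga^{-1}}(x)\asymp h(\ga x).
\end{equation}

\begin{lemma}\label{lem:sequence}
There are $c_0>0$ and $\{\ga_n\}\subset\Ga$ such that $\varphi(\ga_n)\ge c_0$ for all $n$ and, for $\nu$-a.e.\ $x$, we have $c_0\le h(\ga_nx)\le c_0^{-1}$ for all large $n$.
\end{lemma}

\begin{proof}
Let $L:=4\sum_\ga\m(\ga)\norm{\ga}$. Then $\Prob(\norm{W_n}>LN)\le1/4$ for $n\le N$. Also, by \ref{T2},
$$
\sum_{n=1}^N\Prob\big(\varphi(W_n)<c_0,\ \norm{W_n}\le LN\big)\le c_0G_\m(\id,\id)\sum_{\norm{\ga}\le LN}e^{-\delta\norm{\ga}}\le\frac N4
$$
for all $N\geq 1$, if $c_0$ is small. So $\limsup_n\Prob(\varphi(W_n)\ge c_0)\ge1/2$, and with probability at least $1/2$ we have $\varphi(W_n)\ge c_0$ infinitely often.

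Decrease $c_0$ so that $E:=\{c_0\le h\le c_0^{-1}\}$ has $\nu(E)>1/2$. By Equation~\eqref{eqn:SAT}, some sample path has a subsequence $\{\ga_n\}$ with $\varphi(\ga_n)\ge c_0$ and $\nu(\ga_n^{-1}E)\ge1-2^{-n}$. Now apply the Borel--Cantelli lemma.
\end{proof}

We shrink $M_0$, keeping it invariant, so that Lemma~\ref{lem:sequence} holds at all its points.

\begin{lemma}\label{lem:upper}
The function $h$ is bounded on $M_0$ and $\varphi$ is bounded on $\Ga$.
\end{lemma}

\begin{proof}
Given $x\in M_0$, choose $n$ such that $h(\ga_n\alpha x)\le c_0^{-1}$ for every $\alpha\in F$. Then choose $\alpha\in F$ with $(\ga_n,\alpha x)$ aligned. Equations \eqref{eqn:F} and \eqref{eqn:lower} give $h(x)\lesssim h(\alpha x)\lesssim c_0^{-2}$.

Next fix $x_0\in M_0$. Given $\ga$, choose $\alpha\in F$ with $(\ga,\alpha x_0)$ aligned. The same equations give $\varphi(\ga)h(x_0)\lesssim\sup_{M_0}h$.
\end{proof}

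These upper bounds imply an approximate converse to Equation~\eqref{eqn:lower}. It takes the place of the Ancona inequalities \cite{Ancona} on which the earlier arguments rely.

\begin{lemma}\label{lem:ancona}
For each $\epsilon>0$ there is $C_\epsilon>0$ such that: if $x\in M_0$ and $(\ga,x)$ is aligned, then
$$
h(\ga x)\le\epsilon+C_\epsilon\,\varphi(\ga)h(x).
$$
\end{lemma}

\begin{proof}
The set $A:=\{y\in\Ga:\sigma(y^{-1},x)\ge\norm{y}-D\}$ contains $\ga^{-1}$. By Lemma~\ref{lem:upper}, $P_y(x)\lesssim e^{-\delta\norm{y}}$ on $A$. Start the walk at $\ga^{-1}$ and stop the martingale $P_{W_n}(x)$ when the walk leaves $A$. By transience and dominated convergence, the contribution of the paths not stopped by time $n$ tends to zero. Hence
\begin{equation}\label{eqn:exit}
P_{\ga^{-1}}(x)\le\sum_{y\in A,\ ys\notin A}G_\m(\id,\ga y)\,\m(s)\,P_{ys}(x).
\end{equation}
Consider one term. Since $ys\notin A$ and $(\ga,x)$ is aligned,
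$$
\norm{\ga y}\ge\norm{\ga ys}-\norm{s}\ge\norm{\ga}+\norm{y}-2\norm{s}-D.
$$
Since $y\in A$, we have $\sigma((ys)^{-1},x)\ge\norm{y}-\norm{s}-C$. So by Lemma~\ref{lem:upper} the term is at most
$$
Ce^{-\delta\norm{\ga}}\cdot e^{-2\delta\norm{y}}\,\m(s)e^{3\delta\norm{s}}.
$$
The second factor is summable over $(y,s)\in\Ga\times\Ga$. Thus there is a finite set $Z\subset\Ga\times\Ga$, depending only on $\epsilon$, such that the terms outside $Z$ sum to at most $\epsilon e^{-\delta\norm{\ga}}$.

For $(y,s)\in Z$, the triangle inequality and Equation~\eqref{eqn:harnack} give $G_\m(\id,\ga y)\le C_\epsilon e^{-\dist_G(\id,\ga)}$ and $P_{ys}(x)\le C_\epsilon h(x)$. Now multiply Equation~\eqref{eqn:exit} by $e^{\delta\norm{\ga}}$, use Equation~\eqref{eqn:lower}, and rescale $\epsilon$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:thin} parts (1) and (2)}
Given $x\in M_0$, choose $n$ and then $\alpha\in F$ so that $h(\ga_n\alpha x)\ge c_0$ and $(\ga_n,\alpha x)$ is aligned. Lemma~\ref{lem:ancona} with $\epsilon=c_0/2$ and Lemma~\ref{lem:upper} give $1\lesssim h(\alpha x)\lesssim h(x)$. So $c_1:=\inf_{M_0}h>0$, which proves (2).

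Given $\ga$, choose $x\in M_0$ with $(\ga,x)$ aligned. Lemma~\ref{lem:ancona} with $\epsilon=c_1/2$ gives $1\lesssim\varphi(\ga)$. Together with Lemma~\ref{lem:upper} this proves (1). \qed

\subsection{Proof of Theorem~\ref{thm:thin} part (3)}
By part (1) and Equation~\eqref{eqn:kesten}, there is $K>0$ such that, whenever $\norm{\ga}$ is large, the walk visits $\ga$ by time $K\norm{\ga}$ with probability at least $ce^{-\delta\norm{\ga}}$. Call $s\in\Ga$ \emph{long} if $\norm{s}>L$, where $L$ is so large that
$$
1+\sum_{s\text{ long}}\m(s)e^{3\delta\norm{s}}\le e^{\delta/(4K)}.
$$
By Markov's inequality, the probability that the long steps taken by time $K\norm{\ga}$ have total magnitude more than $\norm{\ga}/2$ is at most $e^{-5\delta\norm{\ga}/4}$.

Hence there is $L'\ge L$ with the following property. Every $\ga$ outside the finite set $S:=\{s:\norm{s}\le L'\}$ is a product of at most $K\norm{\ga}$ factors, among which the long ones have total magnitude at most $\norm{\ga}/2$. By induction on the magnitude, every $\ga\notin S$ has $S$-word length at most $K\norm{\ga}+2K\cdot\norm{\ga}/2=2K\norm{\ga}$. The opposite estimate follows from subadditivity. \qed

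\section{Group actions with contracting isometries}\label{sec:contracting}

In this section we prove Theorem~\ref{thm:GH} and Corollary~\ref{cor:twist}. In both settings of Section~\ref{sec:settings}, $\Ga$ is non-amenable and $\mu$ is part of a PS-system with $\norm{\ga}=\dist_X(o,\ga o)$ \cite[Thm.~8.4, Thm.~10.1]{KZ}. Further, $\Ga$ acts properly and contains a contracting isometry, namely a loxodromic or pseudo-Anosov element \cite{Minsky}.

\begin{proposition}\label{prop:thin}
These PS-systems are thin.
\end{proposition}

\begin{proof}
Property~\ref{T1} is clear. If $\delta_\Ga$ is the critical exponent, then $\#\{\ga:\norm{\ga}\le n\}\lesssim e^{\delta_\Ga n}$ by Yang \cite[Thm.~B]{Yang}, and $\delta\ge\delta_\Ga$ by \cite[Coro.~6.6]{Coornaert} and \cite[Prop.~4.23]{Coulon}. This gives \ref{T2}.

The proof of \ref{T3} follows that of Yang's extension lemma. There are contracting $g_1,g_2,g_3\in\Ga$ such that bounded neighborhoods of distinct axes $A_i:=\langle g_i\rangle o$ have bounded intersection \cite[Lem.~2.12]{Yang}. By contraction (see \cite[Sect.~2]{ACT}) there is $D_0$ such that: if nearest-point projections of $p,p'\in X$ to $A_i$ are more than $D_0$ apart, then any geodesic $[p,p']$ passes within $D_0$ of both projections, and stays within $D_0$ of $A_i$ in between.

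If $p$ projected far from $o$ on two axes, then a long initial segment of $[o,p]$ would be close to both. So there is $D_1$ such that every point projects within $D_1$ of $o$ on at least two axes. Let $F:=\{g_1^N,g_2^N,g_3^N\}$, where each $\norm{g_i^N}>2D_0+2D_1$.

Given $p,p'\in X$, choose an axis $A_i$ on which both project within $D_1$ of $o$, and let $\alpha:=g_i^N$. The projections of $p$ and $\alpha p'$ to $A_i$ are more than $2D_0$ apart. So for every $w\in X$, one of $[w,p]$ and $[w,\alpha p']$ passes within $D_2:=D_0+D_1+\max_i\norm{g_i^N}$ of $o$. Apply this with $p=\ga^{-1}o$ and $w=yo$, and let $p'\to x$ along a sequence on which $\alpha$ is constant. It follows that $(\ga,\alpha x)$ is aligned for any $D\ge2D_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:GH}}
Clearly $(2)\Rightarrow(1)$. By Theorem~\ref{thm:thin} and Proposition~\ref{prop:thin}, (1) implies (3) and the last assertion.

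Now assume (3). Then $\sum_\ga e^{-\delta\norm{\ga}}\asymp\sum_\ga G_\m(\id,\ga)=+\infty$. So the PS-system is well-behaved and its conical limit set has full measure \cite[Thms.~4.1, 8.4, 10.1]{KZ}. In particular $\mu$ is ergodic \cite[Coro.~5.2]{KZ}. Moreover, for large $R$ there are $R'>0$, a subset $H\subset\Ga$, and a set $\Lambda\subset M$ with $\mu(\Lambda)>0$ such that:
\begin{itemize}
\item Each point of $\Lambda$ lies in shadows $\mathcal O_R(\ga)$, $\ga\in H$, of arbitrarily small diameter \cite[(PS8)]{KZ}.
\item Each family of such shadows has a disjoint subfamily whose $R'$-shadows cover the original family \cite[Lem.~3.2]{KZ}.
\item $\mu(\mathcal O_{R'}(\ga))\lesssim e^{-\delta\norm{\ga}}$ and $\inf_\ga\nu(\ga^{-1}\mathcal O_R(\ga))>0$. See \cite[Prop.~3.1]{KZ}, where the proof of the second estimate uses only quasi-invariance of the measure.
\end{itemize}
By Equation~\eqref{eqn:harnack} and (3),
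$$
\nu(\mathcal O_R(\ga))\ge e^{-\dist_G(\id,\ga)}\nu(\ga^{-1}\mathcal O_R(\ga))\ge c\,\mu(\mathcal O_{R'}(\ga)).
$$
Applying the covering property to the shadows contained in an open set $U$ gives $\mu(\Lambda\cap U)\lesssim\nu(U)$. So $\nu$ is not singular to $\mu$. Now (2) follows from Theorem~\ref{thm:thin} part (2) and the ergodicity of $\mu$. \qed

\subsection{Proof of Corollary~\ref{cor:twist}}
A multitwist has zero stable translation length on Teichm\"uller space. Its powers have linearly growing word length in $\Mod(\Sigma)$ \cite{FLM}, and hence in any finitely generated subgroup containing it. So the last assertion of Theorem~\ref{thm:GH} fails. \qed

\part{Lattices in higher rank}

\section{A reference measure}

Throughout this part, $\Ga<\Gsf$ is an irreducible lattice and $r$ is the real rank of $\Gsf$. The assumption $r\ge4$ is only used in Section~\ref{sec:ac}.

\subsection{Notation and background}
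Fix an Iwasawa decomposition $\Gsf=\Ksf\Asf\Nsf$ with $\Asf=\exp\fa$. Let $\Psf=\Msf\Asf\Nsf$, let $\Psf^-$ be the opposite parabolic subgroup, and let $\F^-:=\Gsf/\Psf^-$. We write $\abs{g}$ for the distance by which $g$ moves the basepoint of $\Gsf/\Ksf$. The Iwasawa cocycle $B:\Gsf\times\F\to\fa$ is defined by $gk_1\in\Ksf\exp(B(g,k_1\Psf))\Nsf$ for $k_1\in\Ksf$.

For a simple root $\alpha$, let $\Nsf_\alpha:=\exp(\mathfrak g_\alpha+\mathfrak g_{2\alpha})$. Let $\Qsf_\alpha$ be the parabolic subgroup generated by $\Psf^-$ and $\Nsf_\alpha$, and let $Y_\alpha:=\Gsf/\Qsf_\alpha$. Then $\Qsf_\alpha\cap\Msf\Nsf=\Msf\Nsf_\alpha$, and $\Qsf_\alpha$ contains a discrete non-abelian free group.

On any flag manifold $Y$, we let $\lambda$ be the $\Ksf$-invariant probability measure and $j_g:=dg_*\lambda/d\lambda$. We let $\Gsf$ act on $L^2(Y)=L^2(Y,\lambda)$ \emph{as on densities}, and set
$$
\pi(g)u:=j_g\cdot(u\circ g^{-1}),\qquad T_\m:=\sum_\ga\m(\ga)\pi(\ga).
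$$
Thus $u\lambda$ is $\m$-stationary exactly when $T_\m u=u$.

Normalize Haar measure so that $\Omega:=\Ga\backslash\Gsf$ has volume one, and let $\rho(g)\Phi(x):=\Phi(xg)$ on $L^2(\Omega)$. We write $L^2_0$ for functions of mean zero. The following results will be used.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} $\Ga$ is finitely generated, is Zariski dense, and acts ergodically on each $(Y,\lambda)$. An admissible measure has a unique stationary probability measure on each $Y$ \cite[Ch.~10]{BQbook}.
\item\label{F2} Suppose $\m$ is admissible and has a finite exponential moment for $\abs{\cdot}$. For small $\theta>0$ there are $C,q$ with
$$
\sum_\ga\m^{*n}(\ga)\dist(\ga\xi,\ga\xi')^\theta\le Cq^n\dist(\xi,\xi')^\theta\quad\text{for all }\xi,\xi'\in\F
$$
\cite[Ch.~13]{BQbook}. Further, there is $v\in\fa\smallsetminus\{0\}$ such that $(B(W_n,\xi)-nv)/\sqrt n$ converges in law to a non-degenerate Gaussian on $\fa$ \cite[Thm.~4.11]{BQclt}.
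\item\label{F3} If the support of a symmetric probability measure $\beta$ on $\Gsf$ generates a non-amenable closed subgroup, then $\rho(\beta)$ has norm less than one on $L^2_0(\Omega)$. Indeed, irreducible lattices have a strong spectral gap (see \cite[Sect.~1]{KS}). So a tensor power of $L^2_0(\Omega)$ embeds in a multiple of the regular representation \cite{CHH}, and Nevo's spectral transfer \cite{Nevo} applies.
\end{enumerate}

\subsection{Discretization}
The next proposition is a form of the discretization of Furstenberg \cite{Furstenberg} and Lyons--Sullivan \cite{LS}. See \cite{BL} for symmetry and \cite{ALSW} for moment bounds. We include a proof, by splitting as in \cite{Nummelin}.

\begin{proposition}\label{prop:m0}
There is a symmetric probability measure $\m_0$ on $\Ga$, with full support and a finite exponential moment for $\abs{\cdot}$, such that $\m_0*\lambda=\lambda$ on every flag manifold.
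\end{proposition}

\begin{proof}
Let $a$ be the normalized indicator function of $\{\abs{g}\le2\}$, and let $\mathcal A$ be the operator on $\Gsf$ with kernel $a(x^{-1}y)$. Let $\phi_\ga(x):=\epsilon\mathbf 1_{\{|\ga^{-1}x|\le1\}}$ and $\phi:=\sum_\ga\phi_\ga$. Since $\Ga$ is discrete, for small $\epsilon$ the symmetric $\Ga$-invariant kernel
$$
a(x^{-1}y)-\sum_\ga\phi_\ga(x)\phi_\ga(y)
$$
is at least $\frac12a(x^{-1}y)$. Let $\mathcal A'$ be the corresponding operator.

On $L^2(\Omega)$ we have $\langle\mathcal A'\Phi,\Phi\rangle=\langle\rho(a)\Phi,\Phi\rangle-\abs{\langle\Phi,\phi\rangle}^2$. By \ref{F3}, the first term is close to one for a unit vector $\Phi$ only if $\Phi$ is close to a constant, and then the second term is bounded below. Since the kernel is non-negative, $\norm{\mathcal A'}<1$ on $L^2(\Omega)$. Define
$$
\m_0(\ga):=\sum_{n\ge0}\int_\Gsf\phi_{\id}\cdot(\mathcal A')^n\phi_\ga.
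$$
This is symmetric and positive. The $n$-th summand is supported on $\{\abs{\ga}\le2n+2\}$ and has total mass $\langle(\mathcal A')^n\phi,\phi\rangle\le Cq^n$. So $\m_0$ has a finite exponential moment.

Let $w(x):=\int u\,dx_*\lambda$, where $u$ is continuous on a flag manifold. Then $w$ is bounded, $\mathcal Aw=w$, and $\int\phi_\ga w=c\,w(\ga)$ with $c=\int\phi_{\id}$. Hence $w=\mathcal A'w+c\sum_\ga w(\ga)\phi_\ga$. Iterate this identity $n$ times and integrate against $\phi_{\id}$. The remainder is at most $\norm{w}_\infty\langle(\mathcal A')^n1,\phi\rangle\to0$, so $w(\id)=\sum_\ga\m_0(\ga)w(\ga)$. Thus $\m_0*\lambda=\lambda$, and in particular $\m_0$ has mass one.
\end{proof}

Fix such an $\m_0$ and write $T_0:=T_{\m_0}$. Let $\mathcal M$ be the set of probability measures $\m\le2\m_0$, with the $\ell^1$ topology. Note that $\abs{\m-\m_0}\le\m_0$ for $\m\in\mathcal M$.

We have $\sum_\ga\m_0^{*n}(\ga)j_{\ga^{\pm1}}=1$. So if $\abs{c_\ga}\le A\,\m_0^{*n}(\ga)$ for some $A,n$ and all $\ga$, and $u_\ga\in L^2(Y)$, then the Cauchy--Schwarz inequality with weights $\abs{c_\ga}j_{\ga^{\pm1}}$ gives
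\begin{equation}\label{eqn:CS}
\Big\|\sum_\ga c_\ga\pi(\ga^{\pm1})u_\ga\Big\|^2\le A\sum_\ga\abs{c_\ga}\norm{u_\ga}^2.
\end{equation}
In particular, for $\m\in\mathcal M$,
\begin{equation}\label{eqn:T}
\norm{T_0}\le1,\qquad\norm{T_\m}\le\sqrt2,\qquad\norm{T_\m-T_0}^2\le\norm{\m-\m_0}_1.
\end{equation}

\subsection{Almost invariant vectors}
Fix a right $\Msf$-invariant $\chi\in C_c^\infty(\Gsf)$ with $\chi\ge0$ and $\int\chi=1$. For a flag manifold $Y=\Gsf/\Qsf$, define $J=J_\chi:L^2(Y)\to L^2(\Omega)$ by
$$
Ju(\Ga g):=\sum_{\ga\in\Ga}\chi(\ga g)\,u(\ga g\Qsf).
$$
The sum has boundedly many non-zero terms, so $\norm{J_\chi}\le C\norm{\chi}_\infty$ with $C$ depending only on a compact set containing the support of $\chi$. Also define
$$
\Dc(u):=\sum_\ga\m_0(\ga)\norm{u\circ\ga-u}^2=2\norm{u}^2-2\operatorname{Re}\langle T_0u,u\rangle.
$$

\begin{lemma}\label{lem:almost}
If $u_n\in L^2(\Gsf/\Qsf)$ are unit vectors with $\Dc(u_n)\to0$, then
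$$
\langle\rho(p)Ju_n,Ju_n\rangle\to\langle\rho(p)J1,J1\rangle\quad\text{for every }p\in\Qsf.
$$
\end{lemma}

\begin{proof}
Since $\abs{u_n}^2\lambda=\sum_\ga\m_0(\ga)\ga_*(\abs{u_n\circ\ga}^2\lambda)$, this measure is within $2\Dc(u_n)^{1/2}$ of $\m_0*(\abs{u_n}^2\lambda)$ in total variation. By \ref{F1}, $\abs{u_n}^2\lambda\to\lambda$ weakly. Unfolding gives
$$
\langle\rho(p)Ju,Ju\rangle=\sum_\ga\int_Y w_\ga\,u\cdot\overline{u\circ\ga}\,d\lambda,
$$
where $w_\ga\lambda$ is the image of $\chi(gp)\chi(\ga g)\,dg$ in $Y$. Each $w_\ga$ is continuous, and only finitely many are non-zero. As $\norm{u_n\circ\ga-u_n}\to0$, each integral for $u=u_n$ tends to $\int w_\ga\,d\lambda$.
\end{proof}

The following gap is a form of strong ergodicity; compare \cite{Ioana}.

\begin{lemma}\label{lem:gap}
For each simple root $\alpha$, the norm of $T_0$ on $L^2_0(Y_\alpha)$ is less than one.
\end{lemma}

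\begin{proof}
Both $T_0$ and its adjoint $T_0^*u=\sum_\ga\m_0(\ga)u\circ\ga$ preserve $L^2_0(Y_\alpha)$, and
$$
\norm{u}^2-\norm{T_0^*u}^2=\frac12\sum_{\ga,\ga'}\m_0(\ga)\m_0(\ga')\norm{u\circ\ga-u\circ\ga'}^2\ge\m_0(\id)\Dc(u).
$$
So if the lemma fails, there are unit vectors $u_n\in L^2_0(Y_\alpha)$ with $\Dc(u_n)\to0$. Any weak limit of these is $\Ga$-invariant, hence zero. Thus $\int_\Omega Ju_n\to0$.

By \ref{F3}, there is a finitely supported symmetric probability measure $\beta$ on $\Qsf_\alpha$ such that $\rho(\beta)$ has norm at most $q<1$ on $L^2_0(\Omega)$. For every $i\ge1$, Lemma~\ref{lem:almost} gives
$$
1\le\norm{\rho(\beta)^iJ1}=\lim_{n\to\infty}\norm{\rho(\beta)^iJu_n}\le q^i\norm{J1},
$$
which is impossible.
\end{proof}

\section{Transfer operators}

In this section we study a vector-valued version of the operators of Le Page \cite{LePage}. Fix a small $\theta>0$. For a flag manifold $Y$, possibly a point, let $\Bc(Y)$ be the Banach space of $\theta$-H\"older maps $\F\to L^2(Y)$. For $\m\in\mathcal M$ and $k\in\fa^*\otimes\mathbb C$ with $\abs{k}<\theta$, define
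$$
(L_{\m,k}E)(\xi):=\sum_\ga\m(\ga)\,e^{ik(B(\ga,\xi))}\,\pi(\ga^{-1})E(\ga\xi).
$$

We have $\abs{B(\ga,\cdot)}\le\abs{\ga}$, and the Lipschitz constants of $\ga$ and $B(\ga,\cdot)$ are at most $Ce^{C\abs{\ga}}$. So $\xi\mapsto e^{ik(B(\ga,\xi))}E(\ga\xi)$ has norm at most $Ce^{C\theta\abs{\ga}}\norm{E}$. Apply Equation~\eqref{eqn:CS} to the values and the increments of these maps. For small $\theta$, it shows that the series converges in operator norm uniformly in $\m$ and $k$. Hence $L_{\m,k}$ is uniformly bounded on $\Bc(Y)$ and holomorphic in $k$. It also shows that
\begin{equation}\label{eqn:Lcont}
\norm{L_{\m,k}-L_{\m_0,k}}^2\lesssim\sum_\ga\abs{\m(\ga)-\m_0(\ga)}e^{C\theta\abs{\ga}}\to0\quad\text{as }\m\to\m_0\text{ in }\mathcal M.
\end{equation}

\begin{proposition}\label{prop:transfer}
There are $\epsilon_0>0$ and a neighborhood $\mathcal M_0$ of $\m_0$ in $\mathcal M$ with the following properties. For $\m\in\mathcal M_0$ there are a holomorphic function $\ell_\m$ on $\{\abs{k}<\epsilon_0\}$ and a vector $v_\m\in\fa$, with $\abs{\ell_\m}\le2$ and $\abs{v_\m}\asymp1$, such that for all $z\in[1/2,1]$:
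\begin{enumerate}
\item For each simple root $\alpha$ there are operators $\mathcal R_\alpha(k)$ on $\Bc(Y_\alpha)$, holomorphic in $k$ and bounded uniformly in $\m,z,k$, with
$$
(1-zL_{\m,k})\mathcal R_\alpha(k)=(1-z\ell_\m(k))\operatorname{Id}.
$$
\item For real $k$, we have $\abs{1-z\ell_\m(k)}\ge c\,(1-z+\abs{k(v_\m)}+\abs{k}^2)$, with $c$ uniform.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y$ be $Y_\alpha$ or a point, let $L:=L_{\m_0,0}$, and let $\norm{E}\le1$. By Equation~\eqref{eqn:CS} and \ref{F2} with exponent $2\theta$, we have $\sup_\xi\norm{L^nE(\xi)}\le1$ and
$$
\norm{L^nE(\xi)-L^nE(\xi')}^2\le\sum_\ga\m_0^{*n}(\ga)\dist(\ga\xi,\ga\xi')^{2\theta}\le Cq^n\dist(\xi,\xi')^{2\theta}.
$$
So $L$ is power bounded, and $L^nE$ is within $Cq^n$ of the constant map $e_n:=\int L^nE\,d\lambda$. Stationarity gives $\int e_n\,d\lambda=\iint E\,d\lambda\,d\lambda$. On constant maps $L$ acts as $T_0$. By Lemma~\ref{lem:gap},
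$$
L^{2n}E=\iint E\,d\lambda\,d\lambda+O(q^n)\quad\text{in }\Bc(Y).
$$
Thus $1$ is a simple eigenvalue of $L$ and the rest of the spectrum lies in a smaller disc.

By Equation~\eqref{eqn:Lcont} and the perturbation theory of an isolated simple eigenvalue, for $(\m,k)$ near $(\m_0,0)$ we can write
$$
L_{\m,k}=\ell_\m(k)\Pi+L'.
$$
Here $\Pi$ is a rank one projection, $\Pi L'=L'\Pi=0$, and $\norm{(L')^n}\le Cq^n$ uniformly. These objects are holomorphic in $k$ and converge uniformly as $\m\to\m_0$. Integration over $Y_\alpha$ intertwines the operators for $Y_\alpha$ and for a point. It does not kill the eigenvector $\Pi1$, which is close to $1$. So $\ell_\m$ does not depend on $Y$. Part (1) holds with
$$
\mathcal R_\alpha(k):=\Pi+(1-z\ell_\m(k))\sum_{n\ge0}z^n(L')^n(1-\Pi).
$$

For real $k$ we have $\ell_\m(0)=1$ and $\ell_\m(-k)=\overline{\ell_\m(k)}$. So
$$
\log\ell_\m(k)=ik(v_\m)-\tfrac12Q_\m(k)+O(\abs{k}^3)
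$$
for some $v_\m\in\fa$ and some real quadratic form $Q_\m$. By Cauchy's estimates, the error is uniform and $(v_\m,Q_\m)$ is continuous at $\m_0$. When $Y$ is a point, the characteristic function of $B(W_n,\xi)$ is $L_{\m,k}^n1(\xi)=\ell_\m(k)^n(1+O(\abs{k}))+O(q^n)$. Comparing with \ref{F2} shows that $v_{\m_0}\ne0$ and that $Q_{\m_0}$ is positive definite.

After shrinking $\mathcal M_0$ and $\epsilon_0$, we can therefore write $z\ell_\m(k)=e^{-w}$ where $\abs{w}\le1$,
$$
\operatorname{Re}w\ge1-z+c\abs{k}^2,\quad\text{and}\quad\abs{\operatorname{Im}w}\ge\abs{k(v_\m)}-C\abs{k}^3.
$$
Since $\abs{1-e^{-w}}\asymp\abs{w}$, part (2) follows.
\end{proof}

\section{Periodization and a cancellation lemma}

In this section we construct vectors in $L^2(\Omega)$ whose correlations with $Ju$ decay in a half-space of $\fa$. No regularity of $u\in L^2(\F)$ will be required.

\subsection{Hopf coordinates}
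The map
$$
g\mapsto(\xi,\eta,t)=(g\Psf,\ g\Psf^-,\ B(g,\Psf))
$$
identifies $\Gsf/\Msf$ with an open conull subset of $\F\times\F^-\times\fa$. Left multiplication by $s\in\Gsf$ is $(\xi,\eta,t)\mapsto(s\xi,s\eta,t+B(s,\xi))$. On the right, $\Asf$ translates $t$ and fixes $\xi,\eta$, while $\Nsf$ fixes $\xi,t$.

Let $d\tau=\psi\,dg$ be the right $\Msf$-invariant measure on $\Gsf$ corresponding to $d\lambda\,d\lambda\,dt$. The density $\psi$ is smooth and positive. Since $s_*\tau=j_s(\xi)j_s(\eta)\tau$,
\begin{equation}\label{eqn:psi}
e^{-C\abs{s}}\psi(g)\le\psi(sg)\le e^{C\abs{s}}\psi(g).
\end{equation}
There is $c>0$ such that for every bounded $I\subset\fa$,
\begin{equation}\label{eqn:moment}
\int_{\{t(g)\in I\}}e^{c\abs{g}}\,d\tau(g)<+\infty.
\end{equation}
To see this, write $g=k_1n\exp(t)$ with $k_1\in\Ksf$ and $n\in\Nsf$. Then $n\Psf^-$ has law $\lambda$. If $n\Psf^-=k_2\Psf^-$ with $k_2\in\Ksf$, then Gaussian elimination expresses the entries of $\operatorname{Ad}(n)$ as quotients of analytic functions of $k_2$. A small negative power of a non-zero analytic function on $\Ksf$ is integrable, and $\abs{n}\lesssim\log\norm{\operatorname{Ad}(n)}$. This gives Equation~\eqref{eqn:moment}.

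From now on, identify $\fa$ with $\mathbb R^r$ and let $I:=[0,1)^r$.

\begin{lemma}\label{lem:tail}
For all $\Phi\in L^2(\Omega)$ and $R\ge0$,
$$
\int_{\{t(g)\in I,\ \abs{g}\ge R\}}\abs{\Phi}^2d\tau\le Ce^{-cR}\norm{\Phi}^2.
$$
\end{lemma}

\begin{proof}
Let $Z$ be the domain of integration. By unfolding, it suffices to bound $\sum_{\ga g\in Z}\psi(\ga g)$ by $Ce^{-cR}$ for each $g\in\Gsf$. Choose a neighborhood $U\subset\{\abs{s}\le1\}$ of the identity whose translates $U\ga$ are disjoint. By Equation~\eqref{eqn:psi}, the sum is at most $C\sum_{\ga g\in Z}\tau(U\ga g)\le C\tau(UZ)$. On $UZ$, the coordinate $t$ is bounded and $\abs{\cdot}\ge R-1$. Now apply Equation~\eqref{eqn:moment}.
\end{proof}

For a function $E$ on $\F\times\F^-\times\fa$, which we also view as a function on $\Gsf$, let
$$
\norm{E}_*:=\sup_t\,(1+\abs{t})^{2r+2}\norm{E(\cdot,\cdot,t)}_{L^2(\lambda\otimes\lambda)}.
$$
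If this is finite, define the \emph{periodization} $\Pc E(\Ga g):=\sum_\ga(E\psi)(\ga g)$. Equivalently,
$$
\langle\Pc E,\Phi\rangle=\int_\Gsf E\,\overline\Phi\,d\tau\quad\text{for }\Phi\in L^2(\Omega).
$$
We abbreviate $\rho(t):=\rho(\exp t)$. Then $\rho(t)\Pc E=\Pc(E(\cdot,\cdot,\cdot+t))$. Tiling $\fa$ by translates of $I$ and using Lemma~\ref{lem:tail} with $R=0$ gives
\begin{equation}\label{eqn:Pbound}
\norm{\Pc E}\lesssim\norm{E}_*.
\end{equation}

\subsection{Cancellation}
Let $p_\alpha:L^2(\F^-)\to L^2(Y_\alpha)$ be the push-forward of densities. It commutes with $\pi$, and the pull-back $\iota_\alpha:L^2(Y_\alpha)\to L^2(\F^-)$ is an isometric right inverse. Write $\alpha^+(t):=\max\{\alpha(t),0\}$.

\begin{lemma}[Cancellation Lemma]\label{lem:cancel}
Suppose $p_\alpha E(\xi,\cdot,t)=0$ for a.e.\ $(\xi,t)$. Then for all $u\in L^2(\F)$ and $t\in\fa$,
$$
\abs{\langle\Pc E,\rho(t)Ju\rangle}\le C(1+\alpha^+(t))^{-r-1}\norm{E}_*\norm{u}.
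$$
\end{lemma}

\begin{proof}
Assume $\norm{u}=1$. First suppose that $E$ is supported on $\Gsf_I:=\{g:t(g)\in I\}$. We claim that
\begin{equation}\label{eqn:cube}
\abs{\langle\Pc E,\rho(t)Ju\rangle}\le Ce^{-c\alpha^+(t)}\norm{E}_{L^2(\tau)}.
\end{equation}
By Lemma~\ref{lem:tail} we may assume that $\alpha(t)>0$. Let $\Phi:=\rho(t)Ju$. For $n\in\Nsf$ we have $\rho(n)J_\chi u-J_\chi u=J_{\chi(\cdot\,n)-\chi}u$. Conjugation by $\exp(-t)$ contracts the Lie algebra of $\Nsf_\alpha$ by a factor at most $e^{-\alpha(t)}$. Hence
\begin{equation}\label{eqn:smooth}
\norm{\rho(n)\Phi-\Phi}\lesssim\min\{1,e^{-\alpha(t)}\norm{\log n}\}\quad\text{for }n\in\Nsf_\alpha.
\end{equation}

The set $\Gsf_I$ is a union of cosets $g\Nsf_\alpha$. The conditional measure of $\tau$ on such a coset is given by the probability measure $\tau_g$ on $\Nsf_\alpha$ proportional to $\psi(gn)\,dn$. By Equation~\eqref{eqn:moment} and Fubini's theorem, $\int e^{c\abs{n}}\psi(gn)\,dn$ is finite for some $g$. By Equation~\eqref{eqn:psi} it is finite for all $g$, and for small $c>0$ we get
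\begin{equation}\label{eqn:conditional}
\tau_g\le e^{C\abs{g}}\tau_{\id}\quad\text{and}\quad\int\norm{\log n}^c\,d\tau_{\id}(n)<+\infty.
\end{equation}

The fibers of $g\mapsto(g\Psf,g\Qsf_\alpha,t(g))$ are the cosets of $\Msf\Nsf_\alpha$, and $E$ and $\tau$ are right $\Msf$-invariant. So the hypothesis says that $\int E(gn)\,d\tau_g(n)=0$ for a.e.\ $g$. Let $\Xi$ be the distribution of $(g,g')=(g,gn)$ under $d\tau_g(n)\,d\tau(g)$, for $g\in\Gsf_I$. This measure is symmetric and both its marginals are $\tau|_{\Gsf_I}$. Hence $\int E(g)\overline{\Phi(g')}\,d\Xi=0$, and
$$
\abs{\langle\Pc E,\Phi\rangle}^2\le\norm{E}_{L^2(\tau)}^2\int\abs{\Phi(g)-\Phi(g')}^2d\Xi.
$$
By Lemma~\ref{lem:tail}, the pairs with $\abs{g},\abs{g'}\ge R$ contribute at most $Ce^{-cR}$ to the last integral. By symmetry, Lemma~\ref{lem:tail}, and Equations \eqref{eqn:smooth} and \eqref{eqn:conditional}, the other pairs contribute at most
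$$
Ce^{CR}\int\norm{\rho(n)\Phi-\Phi}^2d\tau_{\id}(n)\le Ce^{CR-c\alpha(t)}.
$$
Taking $R$ to be a small multiple of $\alpha(t)$ proves Equation~\eqref{eqn:cube}.

For general $E$, apply Equation~\eqref{eqn:cube} on each tile $s+I$, $s\in\mathbb Z^r$. This gives the bound
$$
C\norm{E}_*\sum_{s\in\mathbb Z^r}(1+\abs{s})^{-2r-2}e^{-c\alpha^+(t+s)}.
$$
The lemma follows, since
\begin{equation}\label{eqn:peetre}
1+\alpha^+(t)\lesssim(1+\alpha^+(t+s))(1+\abs{s}).\qedhere
\end{equation}
\end{proof}

\subsection{An intertwining identity}
For $w\in L^1(\fa)$, let $\rho(w):=\int w(t)\rho(t)\,dt$ and $\hat w(k):=\int w(t)e^{ik(t)}dt$. For $u\in L^2(\F)$ and a Schwartz map $V:\fa^*\to\Bc(\F^-)$, define
$$
E_V(\xi,\eta,t):=\int_{\fa^*}V(k)(\xi)(\eta)\,e^{ik(t)}\,dk\quad\text{and}\quad[u,V]:=\Pc\big(u(\xi)E_V\big).
$$
If $V$ is supported in $\{\abs{k}\le\epsilon_0/2\}$, then integration by parts gives
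\begin{equation}\label{eqn:EV}
\norm{uE_V}_*\lesssim\norm{u}\norm{V}_{C^{2r+2}}.
\end{equation}
The function $\chi/\psi$ is smooth and compactly supported in Hopf coordinates, so it equals $E_{V_0}$ for some Schwartz map $V_0$. Then for any Schwartz function $w$,
\begin{equation}\label{eqn:J}
Ju=[u,V_0]\quad\text{and}\quad\rho(w)Ju=[u,\hat wV_0].
\end{equation}

\begin{lemma}\label{lem:intertwine}
If $\m\in\mathcal M$ and $V$ is supported in $\{\abs{k}\le\epsilon_0/2\}$, then
$$
[T_\m u,V]=[u,L_\m V],\quad\text{where }(L_\m V)(k):=L_{\m,k}V(k).
$$
\end{lemma}

\begin{proof}
Let $\Phi\in L^2(\Omega)$ be right $\Msf$-invariant. In Hopf coordinates it is invariant under $(\xi,\eta,t)\mapsto(\ga\xi,\ga\eta,t+B(\ga,\xi))$. This change of variables gives
$$
\langle[\pi(\ga)u,V],\Phi\rangle=\int u(\xi)\,j_{\ga^{-1}}(\eta)\,E_V\big(\ga\xi,\ga\eta,t+B(\ga,\xi)\big)\,\overline\Phi\,d\lambda\,d\lambda\,dt.
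$$
So $[\pi(\ga)u,V]=[u,V^\ga]$ with $V^\ga(k)(\xi)=e^{ik(B(\ga,\xi))}\pi(\ga^{-1})V(k)(\ga\xi)$. Now sum against $\m$. The series defining $L_{\m,k}$ converges uniformly for complex $k$, hence with all derivatives on the support of $V$. So Equations \eqref{eqn:Pbound} and \eqref{eqn:EV} justify passing to the limit.
\end{proof}

\section{Absolute continuity}\label{sec:ac}

In this section we prove the following stability result and deduce Theorem~\ref{thm:counter}.

\begin{theorem}\label{thm:stability}
Suppose $r\ge4$. There is $\epsilon>0$ such that: if $\m$ is an admissible probability measure with
$$
\m\le2\m_0\quad\text{and}\quad\norm{\m-\m_0}_1<\epsilon,
$$
then the $\m$-stationary measure on $\F$ is equivalent to $\lambda$, with density in $L^2(\F)$.
\end{theorem}

For $u\in L^2(\F)$, let $\omega_u$ be the spectral measure of $Ju$ for the action of $\Asf$. This is the finite measure on $\fa^*$ with
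$$
\langle\rho(t)Ju,Ju\rangle=\int e^{ik(t)}\,d\omega_u(k).
$$
By Lemma~\ref{lem:almost}, a definite part of $\omega_u$ lies near the origin when $u$ is almost $T_0$-invariant. The key estimate bounds this part from above.

\begin{proposition}\label{prop:key}
Suppose $r\ge4$. There are $C,s_0>0$ such that for all $\m\in\mathcal M_0$, $z\in[1/2,1)$, $u\in L^2(\F)$, and $0<s\le s_0$,
$$
\omega_u\big\{k:1-z+\abs{k(v_\m)}+\abs{k}^2\le s\big\}\le C\left(s^{\frac{r-3}2}\norm{u}^2+\frac{\norm{u-zT_\m u}^2}{(1-z)^2}\right).
$$
\end{proposition}

We first derive the two theorems, and then return to the proposition.

\subsection{Proof of Theorem~\ref{thm:stability}}
We claim that there is $C_0$ such that, for all $\m\in\mathcal M_0$ close enough to $\m_0$,
\begin{equation}\label{eqn:resolvent}
(1-z)\norm{u}\le C_0\norm{u-zT_\m u}\quad\text{for all }z\in[1/2,1),\ u\in L^2(\F).
\end{equation}
Otherwise there are $\m_n\to\m_0$, $z_n\in[1/2,1)$, and unit vectors $u_n$ with
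$$
\norm{u_n-z_nT_{\m_n}u_n}/(1-z_n)\to0.
$$
By Equation~\eqref{eqn:T}, $z_n\langle T_0u_n,u_n\rangle\to1$. Since $\norm{T_0}\le1$, we get $z_n\to1$ and $\Dc(u_n)\to0$. By Lemma~\ref{lem:almost} and L\'evy's continuity theorem, $\omega_{u_n}\to\omega_1$ weakly. Further, $\omega_1(\{0\})\ge|\int_\Omega J1|^2=1$.

For fixed $s$, the sets in Proposition~\ref{prop:key} contain a fixed open neighborhood of the origin once $n$ is large. So $1\le Cs^{(r-3)/2}$ for every $s\in(0,s_0]$. This is impossible since $r>3$, and Equation~\eqref{eqn:resolvent} follows.

The operator $1-zT_\m$ is invertible at $z=1/2$ by Equation~\eqref{eqn:T}. By Equation~\eqref{eqn:resolvent}, the set of $z\in[1/2,1)$ where it is invertible is both open and closed. So we can define
$$
h_z:=(1-z)(1-zT_\m)^{-1}1\quad\text{for all }z\in[1/2,1),
$$
and $\norm{h_z}\le C_0$. Since $T_\m$ preserves integrals, $\int h_z\,d\lambda=1$. Let $h\in L^2(\F)$ be a weak limit point of $h_z$ as $z\to1$. Then $T_\m h=h$ and $\int h\,d\lambda=1$.

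Now $\abs{h}\le T_\m\abs{h}$ and both sides have the same integral, so they are equal. Thus a multiple of $\abs{h}\lambda$ is the unique $\m$-stationary probability measure. As $\m$ is admissible, the set $\{h\ne0\}$ is $\Ga$-invariant up to null sets. By ergodicity it is conull. \qed

\subsection{Proof of Theorem~\ref{thm:counter}}
Choose a finite symmetric generating set $S_0$ with $\m_0(S_0)>\max\{1/2,1-\epsilon/2\}$. For a finite set $S\supset S_0$, let $\m_S:=\m_0|_S/\m_0(S)$. Then $\m_S$ is admissible, $\m_S<2\m_0$, and $\norm{\m_S-\m_0}_1=2(1-\m_0(S))<\epsilon$. These conditions are open in the simplex of probability measures on $S$, and $\m_{S_0}$ is symmetric. Now apply Theorem~\ref{thm:stability}. \qed

\subsection{Proof of Proposition~\ref{prop:key}}
All constants below are independent of $\m$, $z$, and $u$. Let $f:=u-zT_\m u$. Fix a smooth function $\zeta$ on $\fa^*$ which is supported in $\{\abs{k}\le\epsilon_0/2\}$ and equals one near the origin. Define a Schwartz function $b$ on $\fa$ and a vector $\Psi\in L^2(\Omega)$ by
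$$
\hat b(k):=\zeta(k)(1-z\ell_\m(k))\quad\text{and}\quad\Psi:=\rho(b)Ju.
$$
By Cauchy's estimates, $\abs{b(t)}\lesssim(1+\abs{t})^{-2r-2}$.

\begin{lemma}\label{lem:decay}
For each simple root $\alpha$ there is $e_\alpha\in L^2(\Omega)$ with $\norm{e_\alpha}\lesssim\norm{f}$ and
$$
\abs{\langle\Psi-e_\alpha,\rho(t)\Psi\rangle}\lesssim(1+\alpha^+(t))^{-r-1}\norm{u}^2\quad\text{for all }t\in\fa.
$$
\end{lemma}

\begin{proof}
Using Proposition~\ref{prop:transfer} part (1), define maps $\fa^*\to\Bc(\F^-)$ by
$$
U_\alpha(k):=\zeta(k)\,\iota_\alpha\mathcal R_\alpha(k)\,p_\alpha V_0(k)\quad\text{and}\quad V_\alpha:=\hat bV_0-(1-zL_\m)U_\alpha.
$$
By Cauchy's estimates, both are uniformly bounded in $C^{2r+2}$. Since $p_\alpha$ commutes with $L_{\m,k}$,
$$
p_\alpha V_\alpha(k)=\hat b(k)\,p_\alpha V_0(k)-\zeta(k)(1-zL_{\m,k})\mathcal R_\alpha(k)\,p_\alpha V_0(k)=0.
$$
By Equation~\eqref{eqn:J} and Lemma~\ref{lem:intertwine},
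$$
\Psi=[u,\hat bV_0]=[u,V_\alpha]+[f,U_\alpha].
$$
Let $e_\alpha:=[f,U_\alpha]$. Then $\norm{e_\alpha}\lesssim\norm{f}$ by Equations \eqref{eqn:Pbound} and \eqref{eqn:EV}. The Cancellation Lemma (Lemma~\ref{lem:cancel}), applied to $uE_{V_\alpha}$, gives the desired estimate with $\rho(t)Ju$ in place of $\rho(t)\Psi$. To finish, write $\rho(t)\Psi=\int b(s)\rho(t+s)Ju\,ds$ and use Equation~\eqref{eqn:peetre}.
\end{proof}

\begin{lemma}\label{lem:convolution}
For every $w\in L^1(\fa)\cap L^2(\fa)$,
$$
\norm{\rho(w)\Psi}\lesssim\norm{w}_2\norm{u}+\norm{w}_1\norm{f}.
$$
\end{lemma}

\begin{proof}
Assume $\norm{w}_1=1$ and let $A:=\norm{w}_2$. Let $\mathcal W$ be the set of functions $w'$ with $\norm{w'}_1\le1$ and $\norm{w'}_2\le A$, and let
$$
N:=\sup_{w'\in\mathcal W}\norm{\rho(w')\Psi}\le\norm{\Psi}<+\infty.
$$
Given $w'\in\mathcal W$, let $w''(t):=\int\overline{w'(s)}\,w'(s+t)\,ds$. By Young's inequality, $w''\in\mathcal W$ and $\norm{w''}_\infty\le A^2$. Further,
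$$
\norm{\rho(w')\Psi}^2=\int_\fa\overline{w''(t)}\,\langle\Psi,\rho(t)\Psi\rangle\,dt,
$$
and replacing $t$ by $-t$ conjugates the integrand.

Let $\mathfrak c_\alpha$ be the cone where $\alpha(t)\ge\abs{\alpha'(t)}$ for every simple root $\alpha'$. The cones $\pm\mathfrak c_\alpha$ partition $\fa$ up to a null set, and $\alpha(t)\asymp\abs{t}$ on $\mathfrak c_\alpha$. Since $w''\mathbf 1_{\mathfrak c_\alpha}\in\mathcal W$, Lemma~\ref{lem:decay} gives
\begin{align*}
\norm{\rho(w')\Psi}^2&\lesssim\sum_\alpha\left(A^2\norm{u}^2\int_\fa(1+\abs{t})^{-r-1}dt+\abs{\langle e_\alpha,\rho(w''\mathbf 1_{\mathfrak c_\alpha})\Psi\rangle}\right)\\
&\lesssim A^2\norm{u}^2+N\norm{f}.
\end{align*}
Taking the supremum gives $N^2\lesssim A^2\norm{u}^2+N\norm{f}$, and hence $N\lesssim A\norm{u}+\norm{f}$.
\end{proof}

We can now finish the proof. Let $\Theta(k):=1-z+\abs{k(v_\m)}+\abs{k}^2$. Choose $s_0\le1$ such that $\zeta=1$ on $\{\abs{k}^2\le s_0\}$. By Proposition~\ref{prop:transfer} part (2), $|\hat b|\ge c\,\Theta$ on $\{\Theta\le s_0\}$.

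For $0<s\le s_0$, let $w_s$ be the Gaussian probability density on $\fa$ with
$$
\hat w_s(k)=\exp\left(-\frac{k(v_\m)^2}{s^2}-\frac{\abs{k}^2}{s}\right).
$$
Then $\hat w_s\ge e^{-2}$ on $\{\Theta\le s\}$. Since $\abs{v_\m}\asymp1$, Plancherel's theorem gives $\norm{w_s}_2^2\lesssim s\cdot s^{(r-1)/2}$. By Lemma~\ref{lem:convolution},
$$
s^2\,\omega_u\{s/2<\Theta\le s\}\lesssim\int|\hat w_s|^2|\hat b|^2\,d\omega_u=\norm{\rho(w_s)\Psi}^2\lesssim s^{\frac{r+1}2}\norm{u}^2+\norm{f}^2.
$$
The set on the left is empty when $s<1-z$. Summing over the scales $2^{-j}s\ge1-z$, $j\ge0$, and using $r>3$, we obtain
$$
\omega_u\{\Theta\le s\}\lesssim s^{\frac{r-3}2}\norm{u}^2+(1-z)^{-2}\norm{f}^2.
$$
This proves Proposition~\ref{prop:key}, and with it Theorems~\ref{thm:stability} and~\ref{thm:counter}. \qed

\begin{thebibliography}{BLLO23}

\bibitem[Anc87]{Ancona} A. Ancona, \emph{Negatively curved manifolds, elliptic operators, and the Martin boundary}, Ann. of Math. 125 (1987).

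\bibitem[ALSW26]{ALSW} B. Anderson-Sackaney, T. de Laat, E. Samei, and M. Wiersma, \emph{Furstenberg discretization with moment control and entropy rigidity}, arXiv:2610.12268.

\bibitem[ACT15]{ACT} G. Arzhantseva, C. Cashen, and J. Tao, \emph{Growth tight actions}, Pacific J. Math. 278 (2015).

\bibitem[BL96]{BL} W. Ballmann and F. Ledrappier, \emph{Discretization of positive harmonic functions on Riemannian manifolds and Martin boundary}, S\'emin. Congr. 1 (1996).

\bibitem[BPS12]{BPS} B. B\'ar\'any, M. Pollicott, and K. Simon, \emph{Stationary measures for projective transformations: the Blackwell and Furstenberg measures}, J. Stat. Phys. 148 (2012).

\bibitem[B\'en26]{Benard} T. B\'enard, \emph{Proof of the singularity conjecture for discrete subgroups of $\mathrm{SL}_2(\mathbb R)$}, arXiv:2609.17506.

\bibitem[BQ16a]{BQclt} Y. Benoist and J.-F. Quint, \emph{Central limit theorem for linear groups}, Ann. Probab. 44 (2016).

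\bibitem[BQ16b]{BQbook} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem[BQ18]{BQreg} Y. Benoist and J.-F. Quint, \emph{On the regularity of stationary measures}, Israel J. Math. 226 (2018).

\bibitem[BHM11]{BHM} S. Blach\`ere, P. Ha\"issinsky, and P. Mathieu, \emph{Harmonic measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem[Bog26]{Bogachev} N. Bogachev, \emph{Singularity of harmonic measures for hyperbolic lattices}, arXiv:2609.40357.

\bibitem[Bol89]{Bolthausen} E. Bolthausen, \emph{A note on the diffusion of directed polymers in a random environment}, Comm. Math. Phys. 123 (1989).

\bibitem[Bou12]{Bourgain} J. Bourgain, \emph{Finitely supported measures on $SL_2(\mathbb R)$ which are absolutely continuous at infinity}, Lecture Notes in Math. 2050 (2012).

\bibitem[BLLO23]{BLLO} M. Burger, O. Landesberg, M. Lee, and H. Oh, \emph{The Hopf--Tsuji--Sullivan dichotomy in higher rank and applications to Anosov subgroups}, J. Mod. Dyn. 19 (2023).

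\bibitem[Coo93]{Coornaert} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).

\bibitem[Cou22]{Coulon} R. Coulon, \emph{Patterson--Sullivan theory for groups with a strongly contracting element}, arXiv:2206.07361.

\bibitem[CHH88]{CHH} M. Cowling, U. Haagerup, and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem[ER26]{ER} A. Eskin and K. Rafi, \emph{Thurston measure is stationary with exponential Teichm\"uller moment}, arXiv:2611.26798.

\bibitem[FLM01]{FLM} B. Farb, A. Lubotzky, and Y. Minsky, \emph{Rank-1 phenomena for mapping class groups}, Duke Math. J. 106 (2001).

\bibitem[Fur71]{Furstenberg} H. Furstenberg, \emph{Random walks and discrete subgroups of Lie groups}, Advances in Probability and Related Topics 1, Dekker, 1971.

\bibitem[Gad14]{Gadre} V. Gadre, \emph{Harmonic measures for distributions with finite support on the mapping class group are singular}, Duke Math. J. 163 (2014).

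\bibitem[GMT17]{GMT} V. Gadre, J. Maher, and G. Tiozzo, \emph{Word length statistics for Teichm\"uller geodesics and singularity of harmonic measure}, Comment. Math. Helv. 92 (2017).

\bibitem[GT20]{GT} I. Gekhtman and G. Tiozzo, \emph{Entropy and drift for Gibbs measures on geometrically finite manifolds}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem[IS88]{IS} J. Imbrie and T. Spencer, \emph{Diffusion of directed polymers in a random environment}, J. Stat. Phys. 52 (1988).

\bibitem[Ioa17]{Ioana} A. Ioana, \emph{Strong ergodicity, property (T), and orbit equivalence rigidity for translation actions}, J. Reine Angew. Math. 733 (2017).

\bibitem[Kai00]{Kaimanovich} V. Kaimanovich, \emph{The Poisson formula for groups with hyperbolic properties}, Ann. of Math. 152 (2000).

\bibitem[KLP11]{KLP} V. Kaimanovich and V. Le Prince, \emph{Matrix random products with singular harmonic measure}, Geom. Dedicata 150 (2011).

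\bibitem[KM96]{KM} V. Kaimanovich and H. Masur, \emph{The Poisson boundary of the mapping class group}, Invent. Math. 125 (1996).

\bibitem[KS09]{KS} D. Kelmer and P. Sarnak, \emph{Strong spectral gaps for compact quotients of products of $\mathrm{PSL}(2,\mathbb R)$}, J. Eur. Math. Soc. 11 (2009).

\bibitem[KZ25a]{KZ} D. M. Kim and A. Zimmer, \emph{Rigidity for Patterson--Sullivan systems with applications to random walks and entropy rigidity}, arXiv:2505.16556.

\bibitem[KZ25b]{KZ2} D. M. Kim and A. Zimmer, \emph{A note on the singularity conjecture for infinite covolume discrete subgroups}, arXiv:2508.05756.

\bibitem[KT26]{KT} P. Kosenko and G. Tiozzo, \emph{Singularity of harmonic measure for finitely supported random walks}, arXiv:2609.19115.

\bibitem[LP82]{LePage} \'E. Le Page, \emph{Th\'eor\`emes limites pour les produits de matrices al\'eatoires}, Lecture Notes in Math. 928 (1982).

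\bibitem[LTV25]{LTV} H. Lee, G. Tiozzo, and W. Van Limbeek, \emph{Singularity of Furstenberg measure for infinite covolume discrete subgroups in higher rank}, arXiv:2508.06329.

\bibitem[Leq22]{Lequen} F. Lequen, \emph{Absolutely continuous Furstenberg measures for finitely-supported random walks}, arXiv:2205.11138.

\bibitem[LS84]{LS} T. Lyons and D. Sullivan, \emph{Function theory, random paths and covering spaces}, J. Differential Geom. 19 (1984).

\bibitem[Min96]{Minsky} Y. Minsky, \emph{Quasi-projections in Teichm\"uller space}, J. Reine Angew. Math. 473 (1996).

\bibitem[Nev98]{Nevo} A. Nevo, \emph{Spectral transfer and pointwise ergodic theorems for semi-simple Kazhdan groups}, Math. Res. Lett. 5 (1998).

\bibitem[Num78]{Nummelin} E. Nummelin, \emph{A splitting technique for Harris recurrent Markov chains}, Z. Wahrsch. Verw. Gebiete 43 (1978).

\bibitem[Tuk89]{Tukia} P. Tukia, \emph{A rigidity theorem for M\"obius groups}, Invent. Math. 97 (1989).

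\bibitem[Woe00]{Woess} W. Woess, \emph{Random walks on infinite graphs and groups}, Cambridge University Press, 2000.

\bibitem[Yan19]{Yang} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019), arXiv:1612.03648.

\end{thebibliography}

\end{document}
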